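\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\coh}{H}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\diag}{diag}
\newcommand{\rat}{\mathbb{Q}}
\newcommand{\inte}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ROI}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
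\newcommand{\hh}{\mathbf{h}}
\newcommand{\ps}{\mathbf{t}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Eis}{\mathrm{Eis}}

\begin{document}

\title[Upper bounds for Bloch-Kato Selmer groups]{On Eisenstein congruences at Saito-Kurokawa points and upper bounds for Bloch-Kato Selmer groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of weight $2r\geq 4$, trivial character and squarefree level $N>1$, and let $V$ be the self-dual twist of its $\p$-adic Galois representation. We prove that $\dim \coh^1_f(\rat,V)\leq C(\log p)^2$ for all sufficiently large ordinary $\p$, where $C$ is an absolute constant. The same holds at non-ordinary primes under two additional hypotheses. Nothing is assumed about the order of vanishing of $L(s,f)$. We show that when Ribet's method accounts for the whole length of a Selmer group, a large number of generators forces a very large number of congruent cusp forms. We then count these cusp forms.
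\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a newform of weight $2r$ and trivial character. Let $\p\mid p$ be a prime of its coefficient field and $V=V_{f,\p}$ the self-dual twist of the associated Galois representation. The rank part of the conjecture of Bloch and Kato (\cite{BK}) predicts that
\begin{equation}\label{eqn:bk}
\dim \coh^1_f(\rat,V)=\ord_{s=r}L(s,f).
\end{equation}
In particular, the left side should not depend on $\p$. Kato proved (\ref{eqn:bk}) when $L(r,f)\neq 0$ (\cite{Kato}).

When $L(r,f)=0$, upper bounds are scarce. Nekov\'a\v r showed that the dimension is at most one if a Heegner cycle has nonzero $\p$-adic Abel-Jacobi image (\cite{Nek}). For $2r\geq 4$ this hypothesis is not known to follow from $L'(r,f)\neq 0$. Kato's theorem bounds the dimension by the order of vanishing of a $p$-adic $L$-function, which is hard to control as $p$ varies. Class field theory, applied to the field cut out by the residual representation, gives a power of the norm of $\p$. The closest earlier result we know is that of Coates, Liang and Sujatha, who bounded the corank of the $p$-primary Tate-Shafarevich group of a CM elliptic curve by $(1/2+o(1))p$ at ordinary primes (\cite{CLS}). In this paper we prove a bound that is polynomial in $\log p$.

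\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $f\in S_{2r}(\Gamma_0(N))$ be a newform with $r\geq 2$ and $N>1$ squarefree. Let $p$ be sufficiently large in terms of $f$, and let $\p\mid p$. Suppose that either
\begin{enumerate}
\item[(O)] $f$ is ordinary at $\p$; or
\item[(N)] $f$ is not ordinary at $\p$, $a_f(p)^2\neq 4p^{2r-1}$, and $a_f(q)=-q^{r-1}$ for some prime $q\mid N$.
\end{enumerate}
Then
\begin{equation*}
\dim \coh^1_f(\rat,V_{f,\p})\leq C(\log p)^2.
\end{equation*}
\end{theorem}

The theorem holds in every analytic rank, and the bound does not depend on the residue degree of $\p$. It falls short of (\ref{eqn:bk}), and even of a bound independent of $p$. It also does not cover level one, because the Eisenstein series we use requires a definite quaternion algebra.

The method is that of Ribet (\cite{Ribet}), which is normally a source of lower bounds. A model is Brown's paper \cite{Brown}. There a special value of $L(s,f)$ produces a congruence modulo $\varpi^{\eta}$ between the Saito-Kurokawa lift of $f$ and non-Maass forms. A lattice construction gives a faithful Hecke module $B$ whose reduction modulo the congruence ideal is a quotient of a dual Selmer group $X$. Fitting ideals then give $\length X\geq \eta$. We refine this last step. Suppose that $X$ needs $s$ generators and the Hecke algebra has rank $n$. Under a hypothesis on the congruence ideal, we prove in Theorem \ref{thm:koszul} that
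\begin{equation}\label{eqn:refined}
\length X\geq \eta+\lfloor s/d\rfloor-d, \qquad d=\lceil \log_2(n+1)\rceil .
\end{equation}
If an Euler system shows that $\length X$ is not much larger than $\eta$, then $s$ is at most about $(\log n)^2$.

The Saito-Kurokawa lift has Galois representation $1\oplus V\oplus\varepsilon$ up to twist, where $\varepsilon$ is the cyclotomic character. Its classical congruences measure $L(r+1,f)$. To reach the central value we view the same representation as a non-classical point of a family of Klingen Eisenstein series on $\GU(3,1)$. We import two results about this family, stated below as Theorems \ref{thm:eisenstein} and \ref{thm:imc}. In weight two they are due to Castella, Liu and Wan (\cite{CLW}) and to Burungale, Skinner, Tian and Wan (\cite{BSTW}). In higher weight they come from the preprints \cite{Wan}, \cite{FW}, \cite{CLW2} and \cite{Xu}, on which Theorem \ref{thm:main} therefore depends. Those papers work at height one primes. We carry out the lattice construction at the Saito-Kurokawa point itself, and we show that the Hecke algebra there has rank at most a power of $p$.

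Several ideas are borrowed. Deforming the Saito-Kurokawa representation to study the central Selmer group is due to Skinner and Urban (\cite{SU}). We use the formalism of Bella\"iche and Chenevier (\cite{BC}), who related Selmer ranks to tangent spaces of eigenvarieties. Inequality (\ref{eqn:refined}) is modelled on the numerical criterion of Wiles and Lenstra and its proof through Koszul complexes (\cite{dSRS}). That criterion has been applied at residually reducible points when a second Selmer group is cyclic (\cite{SW}, \cite{BKl}). We cannot control the second Selmer group. We replace its cyclicity by a theorem of Eakin and Sathaye on reductions of ideals.

\section{Notation}\label{sec:notation}

Fix $f$ and $\p$ as in Theorem \ref{thm:main}. We take $p>\max\{N,2r+1\}$, and so large that the residual image of $V$ contains $\SL_2(\mathbb{F}_p)$. This is possible because $f$ does not have complex multiplication. All implied constants are absolute.

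Let $E/\rat_p$ be a finite extension over which $V$ is defined, with ring of integers $\ROI_E$. Let $E'$ be the completion of its maximal unramified extension. The character $\varepsilon$ has Hodge-Tate weight $1$, and Frobenius elements are arithmetic. Thus $\det V=\varepsilon$, and $V$ is crystalline at $p$ with weights $r$ and $1-r$. For $l\nmid Np$ the Frobenius eigenvalues on $V$ have complex absolute value $l^{1/2}$. For $l\mid N$ inertia acts unipotently and nontrivially, and the eigenvalues are $\mu l$ and $\mu$ with $\mu=\pm1$.

In case (O) let $q$ be any prime dividing $N$. In case (N) let $q$ be the prime in the statement. Choose an imaginary quadratic field $K$ of discriminant $D_K<-4$ such that:
\begin{itemize}
\item every prime dividing $2Np$ other than $q$ splits in $K$;
\item $q$ is inert in case (O) and ramified in case (N).
\end{itemize}
Choose also primes $\ell,\ell'\nmid 2Np$ that are respectively split and inert in $K$. Let $\Sigma$ be the set of primes dividing $2NpD_K\ell\ell'$. By Linnik's theorem these choices can be made so that
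\begin{equation}\label{eqn:size}
\prod_{l\in\Sigma}l\leq p^{O(1)}, \qquad\text{and hence}\qquad \#\Sigma=O(\log p).
\end{equation}

Write $p=v\bar v$ in $K$. Let $G$ be the Galois group of the maximal extension of $K$ unramified outside $\Sigma$. For a prime $w$ of $K$ we write $G_w\supset I_w$ for the decomposition and inertia groups and $q_w$ for the norm. Let $c$ be a complex conjugation, and take $G_{\bar v}=cG_vc$. The Hodge-Tate weights show that $1$, $V$ and $\varepsilon$ have pairwise no common constituent on $G_v$, and likewise on $G_{\bar v}$.

Let $\Gamma$ be the Galois group of the $\inte_p^2$-extension of $K$ and set $\Lambda_0=\ROI_E[[\Gamma]]$. The completion of $\Lambda_0[1/p]$ at the augmentation ideal is
\begin{equation*}
\Lambda=E[[x_+,x_-]],
\end{equation*}
where $x_+$ is the cyclotomic variable and $x_-$ the anticyclotomic one. Set $\Lambda'=E'[[x_+,x_-]]$. For $0\neq h\in\Lambda'$, let $\mult h$ be the least degree of a term of $h$.

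Let $\chi_1:G\to\Lambda_0^\times$ be the tautological character and put
\begin{equation*}
\chi_3=\varepsilon(\chi_1^c)^{-1},\qquad \ps_{\Eis}=\chi_1+\Tr V+\chi_3 .
\end{equation*}
Modulo the augmentation ideal, $\ps_{\Eis}$ is the trace of $1\oplus V\oplus\varepsilon$.

Finally, let $\LL\in\Lambda'$ be the germ of the two-variable $p$-adic $L$-function of Greenberg type attached to $f$ and $K$ (\cite{CLW}, \cite{Wan}). It interpolates $L(V\otimes\chi_1,0)$ at algebraic specializations of $\chi_1$ whose weight is very negative at $v$ and very positive at $\bar v$. Some of these values lie in the region of absolute convergence, so $\LL\neq 0$. The Euler factors at $\Sigma\setminus\{p\}$ are units in $\Lambda'$, so it does not matter whether they are removed.

\section{Congruences between Klingen Eisenstein series and cusp forms}

In this section we record, in our normalization, what is needed from the theory of semi-ordinary forms on $\GU(3,1)$.

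\begin{theorem}\label{thm:eisenstein}
(\cite{CLW}, Theorem 2.9.1 and \S\S5--8; \cite{Wan}, \S3; \cite{FW}) There exist a reduced, finite, torsion-free $\Lambda_0$-algebra $\hh$, a continuous pseudocharacter $\ps:G\to\hh$ of dimension $4$, and continuous characters $\psi_1,\psi_3:G_v\to\hh^\times$ with the following properties.
\begin{enumerate}
\item The values of $\ps$, $\psi_1$ and $\psi_3$ generate $\hh$ over $\Lambda_0$. One has $\ps(c\sigma c)=\varepsilon(\sigma)\ps(\sigma^{-1})$, and $\psi_i=\chi_i$ on $I_v$.
\item There is a Zariski dense set $\mathcal{W}$ of $\overline{\rat}_p$-points of $\Lambda_0$ at which $\chi_1,\chi_3$ have integral weights $h_1,h_3$ at $v$ with $h_3+3<h_1<-r$, and for which the following holds. For every point $z$ of $\hh$ above $\mathcal{W}$, $\ps_z$ is the trace of the semisimple representation $\rho_z$ attached to a cohomological cuspidal automorphic representation of $\GU(3,1)$. The restriction $\rho_z|_{G_v}$ is crystalline and has a filtration $0\subset W_z\subset W'_z\subset\rho_z$ in which $W_z$ has dimension $2$ and weights $r,1-r$, and
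\begin{equation*}
W'_z/W_z\cong\psi_{1,z},\qquad \rho_z/W'_z\cong\psi_{3,z}.
\end{equation*}
\item If $\LL$ is not a unit, there is a $\Lambda_0$-linear map $\theta:\hh\to\Lambda'$ whose reduction modulo $\LL$ is a ring homomorphism taking $\ps$ to $\ps_{\Eis}$ and $\psi_i$ to $\chi_i$.
\end{enumerate}
\end{theorem}

We indicate how this is read off from the references. The ring $\hh$ is a subalgebra of the cuspidal semi-ordinary Hecke algebra, and the $\psi_i$ record the $U_p$-operators. The primes $\ell,\ell'$ are the two auxiliary primes of the construction. Part (2) combines classicity in sufficiently regular weight with the local shape of the Galois representations.

For (3), the constant terms of the Klingen Eisenstein family $\mathbf{E}$ are divisible by $\LL$, so there is a cuspidal family $\mathbf{F}\equiv\mathbf{E}\pmod{\LL}$. The references construct a Fourier-Jacobi functional $\mathrm{FJ}$ such that $\mathrm{FJ}(\mathbf{E})$ is a unit of the Iwasawa algebra times a nonzero constant. We take $\theta(t)=\mathrm{FJ}(t\mathbf{F})/\mathrm{FJ}(\mathbf{F})$. It is important for us that $\theta$ takes values in $\Lambda'$, and not only in $\Lambda'/\LL$.

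We call the points $z$ in (2) \emph{classical}. They are Zariski dense in $\hh$, so an element of $\hh$ that vanishes at all of them is zero.

\section{Residually reducible representations at the Saito-Kurokawa point}\label{sec:lattices}

In this section we construct a local Hecke algebra $\T$ and two fractional ideals $B$ and $C$ whose product cuts out the Eisenstein locus.

\subsection{Removing extra monodromy}

Let $w$ be a prime of $K$ above $\Sigma\setminus\{p\}$. Put $n_w=1$ if $w\mid N$ and $n_w=0$ otherwise. Let $\lambda_1,\dots,\lambda_4$ be the roots of the characteristic polynomial, for $\ps$, of a fixed Frobenius element at $w$. Let $u_w\in\hh$ be the coefficient of $Z^{n_w}$ in
\begin{equation*}
\prod_{1\leq i,j\leq 4}(Z+\lambda_i-q_w\lambda_j).
\end{equation*}
Set $u=\prod_w u_w$, and define $u_{\Eis}\in\Lambda_0$ in the same way from $\ps_{\Eis}$.

\begin{lemma}\label{lem:u}
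We have $u_{\Eis}\neq0$, and $g:=\mult u_{\Eis}\leq 32\,\#\Sigma$.
\end{lemma}

\begin{proof}
Consider the sixteen differences $\lambda_i-q_w\lambda_j$ for $\ps_{\Eis}$. Those with $i=j$ are units. Those formed from two eigenvalues of $V$ are constant, and exactly $n_w$ of them vanish. On the line $x_-=0$, the values of $\chi_1$ and $\chi_3$ at Frobenius have nonzero and opposite logarithmic derivatives, because $\log_p q_w\neq0$. So each remaining difference is nonzero of multiplicity at most one. The factor of $u_{\Eis}$ at $w$ is the product of the nonzero differences.
\end{proof}

For the rest of this section and the next we assume
\begin{equation}\label{eqn:assume}
\mult\LL>g.
\end{equation}
The ring $\hh\otimes_{\Lambda_0}\Lambda$ is torsion-free and generically \'etale over $\Lambda$, hence reduced. It is a product of complete local rings. Let $\T_0$ be the factor picked out by $\theta$ modulo the maximal ideal of $\Lambda'$; its residue field is $E$. We extend $\theta$ linearly and restrict it to $\T_0$, where it is still a ring homomorphism modulo $\LL$. Since $\theta(u)\equiv u_{\Eis}\pmod\LL$, assumption (\ref{eqn:assume}) gives $\mult\theta(u)=g$. In particular $u\neq0$ in $\T_0$. Set
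\begin{equation*}
\T=\T_0/\Ann(u).
\end{equation*}
This is a reduced, finite, torsion-free, local $\Lambda$-algebra in which $u$ is not a zero divisor. Write $\m$ for its maximal ideal and $Q=\T\otimes_\Lambda\Frac\Lambda$, a product of fields.

\subsection{The lattice}

Modulo $\m$, the pseudocharacter $\ps$ is the sum of the traces of three distinct absolutely irreducible representations $1,V,\varepsilon$. We number them $1,2,3$ and write $d_i$ for their dimensions. By Theorem 1.4.4 of \cite{BC}, $\ps$ is the trace of a representation $\rho:G\to\GL_4(Q)$ such that
\begin{equation*}
R:=\T[G]/\ker\ps\;\cong\;\rho(\T[G])=\big(\M_{d_i,d_j}(A_{ij})\big)_{1\leq i,j\leq 3}.
\end{equation*}
The $A_{ij}\subset Q$ are finitely generated $\T$-modules. They satisfy $A_{ii}=\T$ and $A_{ij}A_{jk}\subset A_{ik}$, and $A_{ij}A_{ji}\subset\m$ for $i\neq j$. We write $\rho_{ij}$ for the blocks of $\rho$. Any system of orthogonal idempotents $e_1,e_2,e_3\in R$ lifting the residual ones may be used to define the blocks, and any two such systems are conjugate.

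The trace pairing embeds $R$ in a finite free $\T$-module. So the maps $G\to R/\m^aR$ are continuous, by the Artin-Rees lemma.

\begin{lemma}\label{lem:vbar}
Let $\psi=\varepsilon(\psi_3^c)^{-1}$, a character of $G_{\bar v}$. The idempotents can be chosen so that $\rho_{11}=\psi$, $\rho_{21}=0$ and $\rho_{31}=0$ on $G_{\bar v}$.
\end{lemma}

\begin{proof}
For classical $z$ we have $\rho_z^c\cong\rho_z^\vee(1)$. Hence $\rho_z$ contains a $G_{\bar v}$-stable line with character $\psi_z$. Choose $\tau\in E[G_{\bar v}]$ acting as $1$ on the trivial representation and nilpotently on $V$ and $\varepsilon$. By density, its characteristic polynomial factors over $\hh[1/p]$ as $(Z-\psi(\tau))P(Z)$. At each classical point $P(\tau)$ maps $\rho_z$ into the stable line. Therefore
\begin{equation*}
(\sigma-\psi(\sigma))P(\tau)\in\ker\ps\qquad(\sigma\in G_{\bar v}).
\end{equation*}
Modulo $\m$ we have $P=Z^3$ and $\psi=1$. So $e=P(\tau)/P(\psi(\tau))$ lies in $R$ and lifts the first residual idempotent. It satisfies $\sigma e=\psi(\sigma)e$ for $\sigma\in G_{\bar v}$, which also gives $e^2=e$. Take $e_1=e$.
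\end{proof}

We fix this choice from now on.

\begin{lemma}\label{lem:inertia}
For $w\nmid p$ and $\sigma\in I_w$, the matrix $\rho(\sigma)$ is unipotent and $\rho_{31}(\sigma)\in A_{32}A_{21}$.
\end{lemma}

\begin{proof}
We may assume $w$ lies above $\Sigma$. The image of $I_w$ in each $(R/\m^aR)^\times$ is a compact unipotent group, hence pro-$p$. So $\rho|_{I_w}$ factors through $\inte_p(1)$. Let $\tau$ be a topological generator. Since $\tau$ is conjugate to $\tau^{q_w}$, its eigenvalues over each factor of $Q$ are roots of unity. They are residually $1$ and the residue field has characteristic zero, so they equal $1$.

The logarithm of $\rho(\tau)$ maps the generalized $\lambda$-eigenspace of Frobenius to the generalized $q_w\lambda$-eigenspace. Suppose it had rank greater than $n_w$ over some factor of $Q$. Then more than $n_w$ of the differences $\lambda_i-q_w\lambda_j$ would vanish there, and so would $u_w$. This is impossible, as $u$ is not a zero divisor. Thus $Y=\rho(\tau)-1$ has rank at most $n_w$ over every factor.

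If $n_w=0$ we are done. If $n_w=1$, then $Y^2=0$ and all $2\times2$ minors of $Y$ vanish. Since $V$ is ramified at $w$, some entry $Y_{ab}$ with $a,b\in\{2,3\}$ is a unit of $\T$. The lower left entry of $Y$ is then $Y_{41}=Y_{4b}Y_{a1}/Y_{ab}$, which lies in $A_{32}A_{21}$.
\end{proof}

Put $B=A_{21}$, $C=A_{12}$ and $J=BC$.

\begin{proposition}\label{prop:J}
We have $A_{31}=A_{32}A_{21}$ and $A_{23}A_{31}=JB$. Moreover $A_{ij}A_{ji}\subset J$ for all $i\neq j$, and $A_{23}A_{32}=J$.
\end{proposition}

\begin{proof}
Let $\phi:A_{31}/A_{32}A_{21}\to E$ be $\T$-linear. Then $\phi\circ\rho_{31}$ is a continuous cocycle with values in $E(1)$. By Lemma \ref{lem:inertia} it is unramified outside $p$. By Kummer theory its class lies in $\ROI_K[1/p]^\times\otimes E$.

This space is spanned by generators $\pi_v$ and $\pi_{\bar v}$ of powers of $v$ and $\bar v$. It injects into $\coh^1(K_{\bar v},E(1))$, because $\pi_{\bar v}$ has nonzero valuation and $\pi_v$ is a local unit of infinite order. By Lemma \ref{lem:vbar} the cocycle is therefore a coboundary that vanishes on $G_{\bar v}$, so it is zero. The values of $\rho_{31}$ generate $A_{31}$, so $\phi=0$. Nakayama's lemma gives $A_{31}=A_{32}A_{21}$. It follows that $A_{13}A_{31}\subset A_{12}A_{21}=J$.

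The map $\sigma\mapsto\varepsilon(\sigma)\,c\sigma^{-1}c$ preserves $\ps$. It induces an anti-automorphism of $R$ that exchanges the first and third residual idempotents and fixes the second. The ideal $A_{ij}A_{ji}$ is generated by $\ps(e_iRe_jRe_i)$, so it does not depend on the choice of idempotents. Hence $A_{23}A_{32}=A_{12}A_{21}=J$. Finally $A_{23}A_{31}=A_{23}A_{32}A_{21}=JB$.
\end{proof}

Thus $J$ is the ideal of total reducibility of $\ps$ (\cite{BC}, Proposition 1.5.1). The diagonal blocks define representations $\rho_1,\rho_2,\rho_3$ over $\T/J$. Their traces are uniquely determined by $\ps$, so $\rho_3=\varepsilon(\rho_1^c)^{-1}$ and $\rho_2^c\cong\rho_2^\vee(1)$.

\subsection{The reducible locus}

\begin{proposition}\label{prop:reducible}
We have $\rho_1=\chi_1$, $\rho_3=\chi_3$ and $\rho_2\cong V\otimes_E\T/J$. The map $\Lambda\to\T/J$ is surjective and has nonzero kernel.
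\end{proposition}

\begin{proof}
We will use the following consequence of class field theory. A continuous character of $G$ with values in $1+\m/J$ that is unramified at $v$ and $\bar v$ has finite order, and so is trivial.

For $\tau\in E[G_v]$, both $\psi_1(\tau)$ and $\rho_1(\tau)$ are roots in $\T/J$ of the characteristic polynomial of $\tau$, and they agree modulo $\m$. They are equal whenever their common residue is a simple root. The elements $\tau$ with this property span $E[G_v]$, so $\rho_1=\psi_1$ on $G_v$. In the same way $\rho_3=\psi_3$ on $G_v$. Together with Lemma \ref{lem:vbar} this shows that $\rho_1\chi_1^{-1}$ is unramified at $v$ and $\bar v$. Hence $\rho_1=\chi_1$ and $\rho_3=\chi_3$.

Let $\mathfrak{a}\supset J$ be an ideal of finite codimension. We claim that $\rho_2\bmod\mathfrak{a}$ is crystalline at $v$. The algebra $\mathcal{R}=\hh[G]/\ker\ps$ is finite over $\hh$, again by the trace pairing. It embeds in $\prod_z\End(\rho_z)$, where $z$ runs over the classical points. Let $\mathcal{M}$ be the set of $a\in\mathcal{R}$ such that $\rho_z(a)$ has image in $W_z$ for all $z$. This is a right ideal, stable under left multiplication by $G_v$.

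The module $\mathcal{M}$ is compact and embeds in $\prod_zW_z^4$. So every finite continuous quotient of $\mathcal{M}$ factors through its image in a finite subproduct. That image is a lattice in a crystalline representation with weights in $[1-r,r]$. By Berger's theorem on limits of crystalline representations (\cite{Berger}), the span of the image of $\mathcal{M}$ in $\M_2(\T/\mathfrak{a})$ is crystalline.

Choose $\tau\in\ROI_E[G_v]$ acting nilpotently on $V$ and by nonzero scalars on $1$ and $\varepsilon$. Then $(\tau-\psi_1(\tau))(\tau-\psi_3(\tau))$ lies in $\mathcal{M}$, and its image under $\rho_2$ is invertible. So the image of $\mathcal{M}$ spans $\M_2(\T/\mathfrak{a})$, and the claim follows.

Since $\rho_2^c\cong\rho_2^\vee(1)$, the same holds at $\bar v$. The character $\varepsilon^{-1}\det\rho_2$ is then unramified at $v$ and $\bar v$, hence trivial. So $\rho_2^c\cong\rho_2$. Consequently $\rho_2\bmod\mathfrak{a}$ extends to a deformation of $V$ over $\rat$ that has determinant $\varepsilon$ and is crystalline at $p$.

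For $l\neq p$ we have $\coh^0(\rat_l,\ad^0V(1))=0$, so every class in $\coh^1(\rat_l,\ad^0V)$ is unramified. The tangent space of this deformation problem is therefore $\coh^1_f(\rat,\ad^0V)$, which vanishes by \cite{DFG}. Hence $\rho_2$ is the constant deformation. By Theorem \ref{thm:eisenstein}(1), the map $\Lambda\to\T/J$ is surjective.

Suppose it were injective. We would obtain a homomorphism $\hh\to\Lambda_0$ taking $\ps$ to $\ps_{\Eis}$. Specializing at a point of $\mathcal{W}$ gives a cuspidal automorphic representation of $\GU(3,1)$. At a split prime $l\notin\Sigma$, two of its Satake parameters have a ratio of absolute value $l^{h_1-h_3}>l^3$. This is impossible for an essentially unitary representation of $\GL_4(\rat_l)$.
\end{proof}

\section{The rank of the Hecke algebra}\label{sec:rank}

The tame level in Theorem \ref{thm:eisenstein} is not explicit, and neither is the range of weights in which forms are classical. In this section we bound the rank of $\T$ in a way that depends on neither, by passing to a definite unitary group.

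\begin{proposition}\label{prop:rank}
The rank $n$ of $\T$ over $\Lambda$ satisfies $n\leq p^{O(1)}$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:reducible}, the ideal $J=A_{12}A_{21}=A_{23}A_{32}$ contains a nonzero element of $\Lambda$. So $R\otimes_{\T}Q=\M_4(Q)$.

Let $\hh'$ be the image of $\hh$ in $\T$. It is reduced and torsion-free, of rank at least $n$ over $\Lambda_0$. On each of its components $\ps$ is generically absolutely irreducible. Choose a point of $\mathcal{W}$ above which $\hh'$ is \'etale and all the $\rho_z$ are irreducible. The characters $\psi_{i,z}$ are determined by $\rho_z$ and their weights. We thus obtain at least $n$ pairwise non-isomorphic irreducible representations $\rho_z$, all with the same Hodge-Tate weights.

By base change (\cite{Shin}), each $\rho_z(-2)$ is attached to a regular algebraic, conjugate self-dual, cuspidal representation $\Pi_z$ of $\GL_4(\A_K)$. By Lemma \ref{lem:inertia} and local-global compatibility (\cite{Car1}, \cite{Car2}), $\Pi_z$ has Iwahori-fixed vectors at every finite place. It is unramified above $p$ and outside $\Sigma$.

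Let $K'=\rat\big(\sqrt{1-8\prod_{l\in\Sigma}l}\,\big)$. Put $L=KK'$ and let $F$ be its real quadratic subfield. Every prime of $\Sigma$ splits in $K'$. So $L/F$ is unramified at all finite places and split above $\Sigma$, and $p$ splits completely in $L$. The extension $L/K$ is ramified at some prime outside $\Sigma$. Hence the $\rho_z$ remain irreducible and distinct over $L$.

Let $H/F$ be the totally definite unitary group of the form $\sum_{i=1}^4x_i\bar x_i$ on $L^4$. At the two places above $p$ we identify $H$ with $\GL_4$ using the places of $L$ above $v$. Let $U\subset H(\widehat{\ROI}_F)$ be Iwahori above $\Sigma$ and maximal elsewhere. The base changes of the $\Pi_z$ to $L$ descend to distinct automorphic representations $\pi_z$ of $H$ (\cite{Lab}, Th\'eor\`eme 5.4). They have a common algebraic weight and nonzero $U$-fixed vectors.

Let $h$ be the cardinality of $H(F)\backslash H(\A_{F,f})/U$. The mass of $H(\widehat{\ROI}_F)$ is an absolute constant times $\prod_{j=1}^4|L(1-j,\chi_{L/F}^j)|$ (\cite{GHY}). Finite subgroups of $H(F)\subset\GL_{16}(\rat)$ have bounded order. The functional equation and (\ref{eqn:size}) now give $h\leq p^{O(1)}$.

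Enlarge $E$ if necessary, and let $\varpi_E$ be a uniformizer. Let $M$ be the standard $\ROI_E$-lattice in the algebraic representation of the common weight. Let $\mathcal{S}$ be the module of functions
\begin{equation*}
\varphi:H(F)\backslash H(\A_{F,f})\to M,\qquad \varphi(xk)=k_p^{-1}\varphi(x)\quad(k\in U).
\end{equation*}
Let $t$ be $\diag(p^2,p^2,p,1)$ at both places above $p$. Let $t^*$ be its action on $M$, divided by the least power of $p$ that occurs as an eigenvalue. The normalized Hecke operator is
\begin{equation*}
(U_p\varphi)(x)=\sum_i \nu_it^*\varphi(x\nu_it),\qquad UtU=\coprod_i \nu_itU,\quad \nu_i\in U.
\end{equation*}

Modulo $\varpi_E$, the operator $t^*$ is the projection onto the extreme representation of the Levi subgroup of type $(2,1,1)$. The $\GL_2$-block corresponds to the weights $r$ and $1-r$, so this projection has rank $(2r-1)^2$. Its kernel is stable under $U$. Hence $U_p\varphi\bmod\varpi_E$ is determined by the values of $t^*\varphi\bmod\varpi_E$ at $h$ points. It follows that $U_p$ has at most $(2r-1)^2h$ unit eigenvalues on $\mathcal{S}$, counted with multiplicity.

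Each $\pi_z$ contributes such an eigenvalue. Indeed, above $p$ it is an irreducible unramified principal series, so every ordering of its Satake parameters occurs on its Iwahori-fixed vectors. These parameters are the suitably normalized crystalline Frobenius eigenvalues of $\rho_z|_{G_v}$. Order them compatibly with $W_z\subset W_z'$. The valuation of the resulting eigenvalue of $U_p$ is the sum, over the two places, of the differences between the Newton and Hodge numbers of $W_z$ and of $W'_z$ (compare \cite{Ger}, \S2). These differences vanish by weak admissibility. Therefore $n\leq(2r-1)^2h\leq p^{O(1)}$.
\end{proof}

\section{Congruence ideals and Koszul homology}\label{sec:koszul}

In this section, which is independent of the others, we prove inequality (\ref{eqn:refined}). We use the following theorem.

\begin{theorem}\label{thm:es}
(\cite{ES}) Let $I$ be an ideal of a Noetherian local ring with infinite residue field, and let $m,d\geq1$. Suppose $I^d$ can be generated by fewer than $\binom{m+d}{m}$ elements. Then there are $y_1,\dots,y_m\in I$ with $I^d=(y_1,\dots,y_m)I^{d-1}$.
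\end{theorem}

\begin{theorem}\label{thm:koszul}
Let $\ROI$ be a discrete valuation ring with uniformizer $\varpi$ and infinite residue field. Let $T$ be a local $\ROI$-algebra that is free of rank $n$. Let $B,C\subset T[1/\varpi]$ be finitely generated $T$-modules such that $J=BC$ is contained in $T$ and
\begin{equation*}
T/J=\ROI/\varpi^\eta,\qquad 0<\eta<\infty.
\end{equation*}
Let $X$ be an $\ROI$-module of finite length that surjects onto $B/JB$, and put $s=\dim X/\varpi X$. If $m,d\geq 1$ and $\binom{m+d}{m}>n$, then
\begin{equation*}
\length X\geq\eta+\lfloor s/d\rfloor-m.
\end{equation*}
\end{theorem}

\begin{proof}
Inside $T[1/\varpi][Z,Z^{-1}]$ consider
\begin{equation*}
\mathcal{A}^+=J\oplus\bigoplus_{i\geq1}\big(B^iZ^i\oplus C^iZ^{-i}\big).
\end{equation*}
This is closed under multiplication. Let $\mathcal{A}=\ROI\cdot\mathbf{1}\oplus\mathcal{A}^+$ be the $\ROI$-algebra obtained by formally adjoining an identity. Its degree zero part $\mathcal{A}_0=\ROI\cdot\mathbf{1}\oplus J$ surjects onto $T$. One may think of $\mathcal{A}_0$ as the Hecke algebra with the Eisenstein series put back in.

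Write $X=\bigoplus_{i=1}^s\ROI/\varpi^{k_i}$ with all $k_i\geq1$, and put $k=\sum k_i$. Lift the images of the generators to $b_1,\dots,b_s\in B$. These generate $B$ by Nakayama's lemma. So there are $c_{ij}\in J$ with $\varpi^{k_i}b_i=\sum_jc_{ij}b_j$. Set
\begin{equation*}
a_{ij}=\delta_{ij}\varpi^{k_i}\mathbf{1}-c_{ij}\in\mathcal{A}_0,\qquad \Delta=\det(a_{ij}).
\end{equation*}
The image of $\Delta$ in $T$ kills $B$. It therefore kills $\varpi^\eta\in BC$, so it is zero. The coefficient of $\mathbf{1}$ in $\Delta$ is $\varpi^k$, so the component of $\Delta$ in $J$ is $-\varpi^k$. For every $e\geq0$ we conclude that
\begin{equation}\label{eqn:divisible}
\Delta\in\varpi^e\mathcal{A}\quad\Longrightarrow\quad\varpi^{k-e}\in J\quad\Longrightarrow\quad k\geq\eta+e.
\end{equation}
The case $e=0$ is the usual Fitting ideal bound. We now show that $\Delta$ is highly divisible.

Let $\mathcal{K}$ be the Koszul complex of $\mathcal{A}$ on $b_1Z,\dots,b_sZ$. It is the exterior algebra on symbols $\mathbf{e}_1,\dots,\mathbf{e}_s$, with $\partial\mathbf{e}_j=b_jZ$. The elements $\alpha_i=\sum_ja_{ij}\mathbf{e}_j$ are cycles, and
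\begin{equation*}
\alpha_1\cdots\alpha_s=\Delta\,\mathbf{e}_1\cdots\mathbf{e}_s.
\end{equation*}

The module $B^d$ is $\ROI$-free of rank at most $n$. Apply Theorem \ref{thm:es} to a multiple of $B$ contained in $T$. We get $y_1,\dots,y_m\in B$ with $B^d=\sum y_iB^{d-1}$. Since $B^{d-1}C^d\subset C$, we have
\begin{equation}\label{eqn:Jd}
J^d=B^dC^d\subset\sum_{i=1}^m(y_iZ)\mathcal{A}.
\end{equation}
As $\mathcal{A}_0$ surjects onto $T$, there are $\xi_1,\dots,\xi_m\in\mathcal{K}_1$ with $\partial\xi_i=y_iZ$.

Let $\omega$ be a product of $d$ of the $\alpha_i$. Its coefficients are $d\times d$ minors of $(a_{ij})$, so they lie in $\varpi\mathcal{A}+J^d$. By (\ref{eqn:Jd}) we can write $\omega=\varpi\omega_0+\sum_{i=1}^m(y_iZ)\omega_i$ with all $\omega_i\in\mathcal{K}_d$. Then
\begin{equation*}
\omega-\partial\Big(\sum_{i=1}^m\xi_i\omega_i\Big)=\varpi\omega_0+\sum_{i=1}^m\xi_i\,\partial\omega_i.
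\end{equation*}
So $\omega$ is homologous to a cycle in the ideal $\mathfrak{I}=(\varpi,\xi_1,\dots,\xi_m)$ of $\mathcal{K}$.

Divide the $\alpha_i$ into $M=\lfloor s/d\rfloor$ groups of size $d$ and a remainder. Koszul homology is a ring, so $\alpha_1\cdots\alpha_s$ is homologous to a cycle in $\mathfrak{I}^M$. There are no nonzero boundaries in degree $s$, so $\alpha_1\cdots\alpha_s$ itself lies in $\mathfrak{I}^M$.

Any product of $m+1$ of the $\xi_i$ is zero. If $M\geq m$, it follows that $\mathfrak{I}^M\subset\varpi^{M-m}\mathcal{K}$, and we apply (\ref{eqn:divisible}) with $e=M-m$. If $M<m$ we apply it with $e=0$.
\end{proof}

No hypothesis is made on the number of generators of $C$. It is this module that would be governed by the second Selmer group mentioned in the introduction.

\section{Selmer groups}\label{sec:selmer}

Let $\mathbb{V}=V\otimes_E\Lambda(\chi_1^{-1})$. For a $\Lambda$-module $M$ of finite length, set
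\begin{equation*}
\Sel(M)=\ker\big(\coh^1(G,\mathbb{V}\otimes_\Lambda M)\to\coh^1(K_{\bar v},\mathbb{V}\otimes_\Lambda M)\big),
\end{equation*}
and put $s=\dim_E\Sel(E)$. Restriction to $K$ is injective on $\coh^1_f(\rat,V)$, and $\coh^1_f(\rat_p,V)$ has dimension one. Hence
\begin{equation}\label{eqn:compare}
\dim\coh^1_f(\rat,V)\leq s+1.
\end{equation}

\begin{lemma}\label{lem:X}
There is an $s\times s$ matrix with entries in the maximal ideal of $\Lambda$ whose cokernel $X$ satisfies $\Sel(M)=\Hom_\Lambda(X,M)$, functorially in $M$.
\end{lemma}

\begin{proof}
We have $\coh^0(K_{\bar v},V)=0$, and so $\coh^2(K_{\bar v},V)=0$ by duality. The mapping fibre of $R\Gamma(G,\mathbb{V})\to R\Gamma(K_{\bar v},\mathbb{V})$ is a perfect complex whose formation commutes with base change. Modulo the maximal ideal it has cohomology only in degrees $1$ and $2$. Its Euler characteristic is zero by Tate's local and global formulas. It is therefore represented by a minimal complex $\Lambda^s\to\Lambda^s$. After tensoring with $M$, its first cohomology is $\Sel(M)$. We take the transpose of the differential.
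\end{proof}

Let $\DD$ be the determinant of this matrix. For $w\nmid p$ the cohomology of $K_w$ with coefficients in $V$ vanishes. So the local conditions away from $p$ are immaterial, and $\DD$ is the germ of the characteristic power series of Greenberg's two-variable Selmer group. We need only the following weak form of the main conjecture for that group.

\begin{theorem}\label{thm:imc}
We have $\DD\neq0$ and $\mult\DD\leq\mult\LL$.
\end{theorem}

\begin{proof}
This is assembled from three known results. Let $\LL^\circ$ and $\DD^\circ$ be the germs of the two-variable $p$-adic $L$-function and characteristic power series for the ordinary local conditions in case (O), and for the signed local conditions of \cite{CLW2} in case (N).
\begin{enumerate}
\item[(a)] The Eisenstein congruences show that $\LL$ divides $\DD$ at every height one prime not pulled back from the cyclotomic Iwasawa algebra (\cite{CLW}, Theorem 8.2.1; \cite{Wan}, \S3; \cite{FW}). In $\Lambda'$ the only excluded prime is $(x_+)$.
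\item[(b)] The reciprocity laws for Beilinson-Flach classes make the two main conjectures equivalent: $\DD\neq0$, and $\DD/\LL$ is a unit times $\DD^\circ/\LL^\circ$. See \cite{Xu} in case (O) and \cite{CLW2} in case (N); both follow \cite{BSTW}.
\item[(c)] On the line $x_-=0$, the function $\LL^\circ$ is nonzero and divisible by $\DD^\circ$. This is Kato's divisibility for $f$ and for its twist by the character of $K$ (\cite{Kato}, Theorems 12.5 and 17.4; see \cite{CLW2} for the signed form).
\end{enumerate}
By (a) we can write $\DD/\LL=h/x_+^e$ with $h\in\Lambda'$ and $e\geq0$. By (b) and (c), the restriction of $h$ to the line $x_-=0$ vanishes to order at most $e$. Hence $\mult h\leq e$.
\end{proof}

\begin{lemma}\label{lem:surj}
Assume (\ref{eqn:assume}). Then there is a surjection of $\Lambda$-modules $X\to B/JB$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:reducible} we may change basis in the second block so that $\rho_2=V\otimes\T/J$. We have $A_{23}A_{31}=JB$ by Proposition \ref{prop:J}. So $\sigma\mapsto\rho_{21}(\sigma)\chi_1(\sigma)^{-1}$ is a cocycle with values in $\mathbb{V}\otimes B/JB$. It vanishes on $G_{\bar v}$ by Lemma \ref{lem:vbar}. Its images in the finite length quotients of $B/JB$ define a map $X\to B/JB$.

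Suppose $\phi:B/JB\to E$ kills the image of this map. Then $\phi\circ\rho_{21}$ is a coboundary that vanishes on $G_{\bar v}$, so it is zero. The entries of $\rho_{21}$ generate $B/JB$ over $\Lambda$, so $\phi=0$. Nakayama's lemma gives the result.
\end{proof}

\section{An upper bound on the Selmer group}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\lambda=\mult\LL$. Lemma \ref{lem:X} and Theorem \ref{thm:imc} give $s\leq\mult\DD\leq\lambda$. Lemma \ref{lem:u} and (\ref{eqn:size}) give $g=O(\log p)$. If $\lambda\leq g$, the theorem follows from (\ref{eqn:compare}). So we may assume (\ref{eqn:assume}).

We restrict everything to a line. Choose a nonzero $\delta\in\Lambda$ such that $\delta\in J$, the modules $\delta B$ and $\delta C$ lie in $\T$, and $\T[1/\delta]$ is free over $\Lambda[1/\delta]$. Let $\ROI=E'[[\varpi]]$. Choose a homomorphism $\Lambda'\to\ROI$, sending $x_\pm$ to constant multiples of $\varpi$, under which each of $\delta$, $\LL$, $\DD$ and $\theta(u)$ has valuation equal to its multiplicity.

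Let $T$ be the quotient of $\T\otimes_\Lambda\ROI$ by its torsion. It is local and free of rank $n$. Let $B_\ROI,C_\ROI\subset T[1/\varpi]$ be the $T$-modules generated by the images of $B$ and $C$. Then $B_\ROI C_\ROI=JT$. By Proposition \ref{prop:reducible} and the choice of $\delta$, we have $T/JT=\ROI/\varpi^\eta$ with $\eta$ finite.

We claim that $\eta\geq\lambda-g$. Regard $\theta$ as a map $\T_0\to\ROI$, and define
\begin{equation*}
\theta'(a)=\theta(ua)/\theta(u).
\end{equation*}
We know that $\theta(ua)\equiv\theta(u)\theta(a)\pmod{\varpi^\lambda}$ and that $\theta(u)$ has valuation $g$. So $\theta'$ takes values in $\ROI$ and is congruent to $\theta$ modulo $\varpi^{\lambda-g}$. It factors through $\T$. Being linear with torsion-free target, it also induces a map $T\to\ROI$.

Reducing this map gives a surjective ring homomorphism $T\to\ROI/\varpi^{\lambda-g}$ that takes $\ps$ to $\ps_{\Eis}$. Since $\ps_{\Eis}$ is totally reducible, the homomorphism kills $J$. This proves the claim, and in particular $\eta>0$.

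The module $X\otimes_\Lambda\ROI$ needs exactly $s$ generators and has length $\mult\DD\leq\lambda$. By Lemma \ref{lem:surj} it surjects onto $B_\ROI/JB_\ROI$. Take $m=d=\lceil\log_2(n+1)\rceil$, so that $\binom{m+d}{m}\geq2^d>n$. Theorem \ref{thm:koszul} gives
\begin{equation*}
\lambda\geq(\lambda-g)+\lfloor s/d\rfloor-d.
\end{equation*}
Combining this with (\ref{eqn:compare}), we obtain
\begin{equation*}
\dim\coh^1_f(\rat,V)\leq s+1\leq d\,(d+g+1).
\end{equation*}
Proposition \ref{prop:rank} gives $d=O(\log p)$. Since also $g=O(\log p)$, the theorem follows.
\end{proof}

\begin{thebibliography}{BSTW24}

\bibitem[BC09]{BC} J.~Bella\"iche and G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).

\bibitem[Ber04]{Berger} L.~Berger, \emph{Limites de repr\'esentations cristallines}, Compos. Math. 140 (2004).

\bibitem[BKl13]{BKl} T.~Berger and K.~Klosin, \emph{On deformation rings of residually reducible Galois representations and $R=T$ theorems}, Math. Ann. 355 (2013).

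\bibitem[BK90]{BK} S.~Bloch and K.~Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.

\bibitem[Bro11]{Brown} J.~Brown, \emph{On the cuspidality of pullbacks of Siegel Eisenstein series and applications to the Bloch-Kato conjecture}, Int. Math. Res. Not. (2011); preprint 2007.

\bibitem[BSTW24]{BSTW} A.~Burungale, C.~Skinner, Y.~Tian and X.~Wan, \emph{Zeta elements for elliptic curves and applications}, arXiv:2409.01350.

\bibitem[Car12]{Car1} A.~Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).

\bibitem[Car14]{Car2} A.~Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).

\bibitem[CLW22]{CLW} F.~Castella, Z.~Liu and X.~Wan, \emph{Iwasawa-Greenberg main conjecture for non-ordinary modular forms and Eisenstein congruences on $\GU(3,1)$}, Forum Math. Sigma 10 (2022); arXiv:2109.08375.

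\bibitem[CLW26]{CLW2} F.~Castella, Z.~Liu and X.~Wan, \emph{Kato's main conjecture for nonordinary modular forms}, arXiv:2608.29470.

\bibitem[CLS10]{CLS} J.~Coates, Z.~Liang and R.~Sujatha, \emph{The Tate-Shafarevich group for elliptic curves with complex multiplication II}, Milan J. Math. 78 (2010).

\bibitem[dSRS97]{dSRS} B.~de Smit, K.~Rubin and R.~Schoof, \emph{Criteria for complete intersections}, Modular forms and Fermat's last theorem, Springer, 1997.

\bibitem[DFG04]{DFG} F.~Diamond, M.~Flach and L.~Guo, \emph{The Tamagawa number conjecture of adjoint motives of modular forms}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).

\bibitem[ES76]{ES} P.~Eakin and A.~Sathaye, \emph{Prestable ideals}, J. Algebra 41 (1976).

\bibitem[FW21]{FW} O.~Fouquet and X.~Wan, \emph{The Iwasawa main conjecture for universal families of modular motives}, arXiv:2107.13726.

\bibitem[GHY01]{GHY} W.~T.~Gan, J.~Hanke and J.-K.~Yu, \emph{On an exact mass formula of Shimura}, Duke Math. J. 107 (2001).

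\bibitem[Ger19]{Ger} D.~Geraghty, \emph{Modularity lifting theorems for ordinary Galois representations}, Math. Ann. 373 (2019).

\bibitem[Kat04]{Kato} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).

\bibitem[Lab11]{Lab} J.-P.~Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, On the stabilization of the trace formula, International Press, 2011.

\bibitem[Nek92]{Nek} J.~Nekov\'a\v r, \emph{Kolyvagin's method for Chow groups of Kuga-Sato varieties}, Invent. Math. 107 (1992).

\bibitem[Rib76]{Ribet} K.~Ribet, \emph{A modular construction of unramified $p$-extensions of $\rat(\mu_p)$}, Invent. Math. 34 (1976).

\bibitem[Shi14]{Shin} S.~W.~Shin, \emph{On the cohomological base change for unitary similitude groups}, appendix to a paper of W.~Goldring, Compos. Math. 150 (2014).

\bibitem[SU06]{SU} C.~Skinner and E.~Urban, \emph{Sur les d\'eformations $p$-adiques de certaines repr\'esentations automorphes}, J. Inst. Math. Jussieu 5 (2006).

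\bibitem[SW97]{SW} C.~Skinner and A.~Wiles, \emph{Ordinary representations and modular forms}, Proc. Nat. Acad. Sci. USA 94 (1997).

\bibitem[Wan16]{Wan} X.~Wan, \emph{Iwasawa main conjecture for non-ordinary modular forms}, arXiv:1607.07729; incorporated in \cite{FW}.

\bibitem[Xu26]{Xu} R.~Xu, \emph{Zeta elements for $p$-ordinary modular forms over imaginary quadratic fields and applications}, arXiv:2609.38558.

\end{thebibliography}

\end{document}
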